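# Exact long-wave damping of spin waves in amorphous ferromagnets with structure disorder of arbitrary strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Tyablikov equation for a three-dimensional amorphous Heisenberg ferromagnet is studied without decoupling the configurational averages and without linearizing the mean-field equation for the atomic moments. The long-wave spin-wave line is proved to be Lorentzian, with a width of order $q^5$. The coefficient is found exactly, at any strength of disorder, in terms of static fluctuations of the magnetization and of the exchange stiffness. It can be positive even when the structure factor vanishes at zero wave vector. At zero temperature the result is exact for the quantum Heisenberg model.

## Introduction

A spin wave in an amorphous ferromagnet is scattered by the irregular exchange bonds and, at nonzero temperature, by the irregular mean moments. Kaneyoshi modelled these moments as independent Gaussian variables. Vakarchuk, Tkachuk and Kuliy [1] related them to the density by linearizing the mean-field equation. After a second-order decoupling of the averages they obtained the damping

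$$\Gamma=\frac{7}{12\pi}\,\frac{D}{n}\,\tilde S(0)\,q^5. \tag{0.1}$$

Here $D$ is the stiffness constant, $n$ the density, and $\tilde S$ the structure factor enhanced by the moment fluctuations. Neither approximation is controlled for strong disorder.

The stiffness is known to reduce to a conductivity problem [2]. The damping has been studied further mainly for the equivalent problem of sound. Diagrammatic expansions give the Rayleigh law [3], and simulations relate its coefficient to fluctuations of the elastic moduli [4]. Szamel and Flenner [5] derived an expression in terms of the normal modes of the disordered solid. These works do not bound the remainder on the time scale of the damping.

The rigorous results cover other regimes. Wave damping is established for weak disorder [6, 7], and the averaged Green function at zero energy is understood for small contrast [8]. At arbitrary contrast, long-time homogenization [9] follows a wave in three dimensions for $o(q^{-1})$ periods. The damping acts after about $q^{-3}$ periods.

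The aim of this paper is to reach that time at arbitrary contrast, and to find the line shape and the exact coefficient that replaces (0.1). To our knowledge this has not been done before. The result is the theorem of Section 5.

The proof sums all short-distance scattering into an auxiliary operator, whose fluctuations are small because the wavelength is large. Section 2 adapts the sensitivity method of stochastic homogenization [10]. Section 4 follows the strategy of Black, Drogin and Hernández [7] for the weakly disordered Anderson model: a dispersive bound, then concentration, then a self-consistent equation.

## 1. Green functions of the amorphous Heisenberg ferromagnet

Consider spins $1/2$ at random points $R_i\in\mathbb R^3$, with
$$H=-\tfrac12\sum_{i\ne j}J_{ij}\,\mathbf S_i\cdot\mathbf S_j-h\sum_iS^z_i,\qquad J_{ij}=J(|R_i-R_j|).$$
The Tyablikov equation for $G_{ll'}=\langle\!\langle S_l^+|S^-_{l'}\rangle\!\rangle$ is

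$$(E-h)G_{ll'}=2\sigma_l\delta_{ll'}+\sum_jJ_{lj}(\sigma_jG_{ll'}-\sigma_lG_{jl'}). \tag{1.1}$$

At $T=0$, $h\ge0$, we have $\sigma_l=1/2$ and (1.1) is exact. For $T>0$ we take $h>0$ and determine $\sigma_l$, as in [1], from the mean-field equation (2.1).

Divide space into unit cells labelled by $x\in\mathbb Z^3$. We make three assumptions.

* **(A1)** Every cell contains between $1$ and $n_0$ atoms.
* **(A2)** $J$ is nonnegative, bounded and of finite range. Atoms in the same or adjacent cells are joined by a chain of boundedly many bonds with $J\ge J_0>0$.
* **(A3)** The structure is a translation-covariant function of independent, identically distributed variables $\omega_x$. Replacing $\omega_w$ by an independent copy $\omega'_w$ changes the content of cell $0$ with probability at most $Ce^{-c|w|}$.

No parameter is assumed small. An isotropic example is the saturated random sequential packing of spheres, with $J\ge J_0$ up to two diameters. Here (A3) follows from the exponential stabilization proved in [11].

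**Reduction to a network.** Give each cell $n_0$ sites $v$ and fill the first ones with its atoms. Put $m_v=\sigma_v$ on atoms and $m_v=0$ on empty sites. Put $a_{vv'}=J_{vv'}\sigma_v\sigma_{v'}$ between atoms. Join each empty site to the first atom of its cell by a bond with $a=1$, and set all other $a_{vv'}=0$. These dangling bonds do not affect the equation on the atoms.

Let $\nabla u$ list the differences of $u$ over all pairs of sites within a fixed distance exceeding the range of $J$. Each pair is assigned to a cell in a translation-invariant way. Set $A=\nabla^*a\nabla$. The moments are bounded below (Section 2), so (A2) gives

$$c\|\nabla u\|^2\le\langle u,Au\rangle\le C\|\nabla u\|^2. \tag{1.2}$$

The solution of (1.1) is $-2m\mathcal Rm$, where $\mathcal R=(A-zm)^{-1}$ and $z=E-h$.

Write
$$\varepsilon=|q|,\qquad\hat q=q/\varepsilon,\qquad z=\varepsilon^2\zeta,\qquad e_k(x)=e^{i\varepsilon k\cdot x}.$$
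Throughout, $\varepsilon$ is small and $|\zeta|\le\zeta_*$, where $\zeta_*$ is a large fixed number. For functions of the form $e_k\times$(stationary), use the product $(u,u')=\mathbb E\sum_{v\in\text{cell }0}\bar u_vu'_v$. An $\ell^2$ bound for a covariant operator with summable kernel also holds for this product, as one sees by restricting $u$ to growing cubes.

Let $\bar m=\mathbb E\sum_{v\in\text{cell }0}m_v$ and $f_q(v)=m_ve^{iq\cdot R_v}$. The averaged Green function, normalized to unit spectral weight, is

$$\mathcal G(q,E)=-\bar m^{-1}(f_q,\mathcal Rf_q)=\int\frac{\mu_q(dE')}{E-E'}. \tag{1.3}$$

By the spectral theorem for $m^{-1/2}Am^{-1/2}$ on the atoms, $\mu_q$ is a probability measure. It is the line shape.

Put $\partial u=(\nabla u,\varepsilon u)$ and $b=\operatorname{diag}(a,-\zeta m)$, so that $A-zm=\partial^*b\,\partial$. Taking real and imaginary parts, and using (A1) and (1.2), gives

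$$|\langle u,(A-zm)u\rangle|\ge c\,\mathrm{Im}\,\zeta\,\|\partial u\|^2,\qquad \|\partial\mathcal R\partial^*\|\le C/\mathrm{Im}\,\zeta. \tag{1.4}$$

**The auxiliary operator.** Let $W_0$ be the moving average over the cube $|x|_\infty\le\theta/\varepsilon$, and let $W=W_0^2$. Its symbol $\chi_\varepsilon(k)\ge0$ satisfies
$$\chi_\varepsilon(k)\le C\prod_i(1+|k_i|)^{-2}$$
in the Brillouin zone. It tends to $\chi(k)=\prod_i(\sin\theta k_i/\theta k_i)^2$.

For $f\in\ell^2(\mathbb Z^3)$, let $Uf$ equal $\sqrt\kappa\,\varepsilon n_0^{-1}(Wf)(x)$ at each site of cell $x$. Thus $U=\partial^*jW$ with a constant matrix $j$. Define

$$B=A-zm+UU^*,\quad N=\partial B^{-1}\partial^*,\quad \Psi=NjW,\quad K=U^*B^{-1}U. \tag{1.5}$$

Poincaré's inequality gives $\varepsilon^2\|u\|^2\le C\kappa^{-1}\|U^*u\|^2+C\theta^2\|\nabla u\|^2$. We fix $\theta$ small and then $\kappa$ large, so that

$$\mathrm{Re}\langle u,Bu\rangle\ge c\|\partial u\|^2\qquad(|\zeta|\le\zeta_*). \tag{1.6}$$

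The kernels of $N$ and $K$ are symmetric, and $K$ is self-adjoint for real $\zeta$. The resolvent identity gives

$$G:=(1-K)^{-1}=1+U^*\mathcal RU. \tag{1.7}$$

For $\mathrm{Im}\,\zeta>0$ it follows that $\mathrm{Im}\,G\ge0$ and $\|G\|\le C/\mathrm{Im}\,\zeta$. Bars will denote averages. The operators $\bar K$ and $\bar G$ are convolutions, with symbols $\bar K(k)$ and $\bar G(k)$.

**Lemma 1.** *There is $\beta>0$ with the following property. Let $g=\beta_1\log(1+|x-x_0|/L)+g_1$, where $|\beta_1|\le\beta$, $L\ge1$, and $g_1$ has Lipschitz constant at most $\beta\varepsilon$. Then $\|e^gNe^{-g}\|\le C$.*

*Proof.* This is the Combes–Thomas argument. By truncation we may take $g$ bounded. Put $\langle x\rangle=1+|x|$ and $w(x)=1+(\varepsilon\langle x-x_0\rangle)^{-1}$. Hardy's inequality in three dimensions gives $\varepsilon\|wu\|\le C\|\partial u\|$.

Conjugation by $e^{\pm g}$ changes $\partial u$ by at most $C\beta\varepsilon\|wu\|$ in norm. The kernel of $UU^*$ is $O(\varepsilon^5)$ and vanishes unless $|x-x'|\le C/\varepsilon$. In that range $|e^{g(x)-g(x')}-1|\le C\beta w(x)w(x')$. Hence the form of $B$ changes by at most $C\beta\|\partial u\|^2$, and (1.6) survives for small $\beta$. ∎

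Let $\rho(x)=e^{-\beta\varepsilon|x|}$. The columns of $W$ and $W_0$ have norm $O(\varepsilon^{3/2})$, and $\bar\Psi=W_0\bar NjW_0$ because convolutions commute. Lemma 1 therefore gives

$$|K(x,y)|+|\bar\Psi(x,y)|\le C\varepsilon^3\rho(x-y),\qquad|\Psi(x,y)|\le C\varepsilon^{3/2}\rho(x-y). \tag{1.8}$$

The same conjugation applied to (1.4) gives

$$|G(x,y)|\le C(\mathrm{Im}\,\zeta)^{-1}e^{-c\varepsilon\,\mathrm{Im}\zeta\,|x-y|}. \tag{1.9}$$

## 2. The dependence of the moments and of the response on the structure

A superscript $w$ means that $\omega_w$ is replaced by $\omega'_w$, and $\delta_wF=F-F^w$. The norm $\|\cdot\|_p$ is that of $L^p$ over the disorder. The mean-field equation is

$$\sigma_i=\tfrac12\tanh\frac{y_i}{2T},\qquad y_i=h+\sum_jJ_{ij}\sigma_j. \tag{2.1}$$

**Lemma 2.** *Equation (2.1) has a unique nonnegative solution, and $\sigma_i\ge\frac12\tanh(h/2T)$. For all $p\ge1$,*

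$$\|\delta_wb(x)\|_p\le Ce^{-c|w-x|/p}. \tag{2.2}$$

*Proof.* Any nonnegative solution lies between $\frac12\tanh(h/2T)$ and $\frac12$. On this set, regard (2.1) as a map of the variables $\log\sigma_i$. Since $\tanh$ is concave, the row sums of its Jacobian are at most $(y_i-h)/y_i\le1-c$. The map is thus a finite-range contraction in the supremum norm.

By iteration, two structures that agree within distance $r$ of an atom give it moments differing by at most $Ce^{-cr}$. Take $r=|w-x|/2$ and use (A3). This proves (2.2) for $p=1$, and boundedness of $b$ gives the other $p$. At $T=0$, (2.2) follows directly from (A3). ∎

We use two Efron–Stein inequalities. For scalar $F$ and $p\ge2$ [12],

$$\|F-\mathbb EF\|_p\le C\sqrt p\,\Big\|\Big(\sum_w|\delta_wF|^2\Big)^{1/2}\Big\|_p. \tag{2.3}$$

For a Hermitian matrix $X$ and an integer $p\ge1$ [13],

$$\mathbb E\operatorname{tr}(X-\mathbb EX)^{2p}\le(2p)^p\,\mathbb E\operatorname{tr}\Big(\sum_w(\delta_wX)^2\Big)^p. \tag{2.4}$$

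Both extend to countably many variables by conditioning and Jensen's inequality.

**Lemma 3.** *For each $p<\infty$ there are $C,\alpha>0$ such that*

$$\|\Psi(x,y)\|_p\le C\varepsilon^3\rho(x-y), \tag{2.5}$$

$$\big\|\Psi(x,y)-\mathbb E[\Psi(x,y)\mid\omega_w,\ |w-x|\le r]\big\|_p\le Cr^{-\alpha}\varepsilon^3\rho(x-y)^{\alpha}. \tag{2.6}$$

*Proof.* Fix $y$ and put $u=B^{-1}U\delta_y$, so that $\Psi(\cdot,y)=\partial u$. Let
$$\rho_*=\varepsilon^3\rho(x-y),\qquad M_p=\sup_x\|\partial u(x)\|_p/\rho_*.$$
By (1.8), $M_p\le C\varepsilon^{-3/2}$. Take $p\ge6/\beta$ and $C\le L\le\varepsilon^{-1/3}$. The constants in steps (a)–(c) do not depend on $p$ or $L$.

(a) *Averages.* Let $F=\sum_{x'}g(x')\cdot\partial u(x')$, with $g$ deterministic and supported within distance $CL$ of $x$. The resolvent identity gives
$$\delta_wF=-\sum_{x'}(Ng)(x')\cdot\delta_wb(x')\,\partial u^w(x').$$
By the Cauchy–Schwarz inequality,

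$$|\delta_wF|^2\le C\sum_{x'}|Ng(x')|^2\langle w-x'\rangle^4|\delta_wb(x')|^2|\partial u^w(x')|^2. \tag{2.7}$$

Define $Z(x')^2=\sum_w\langle w-x'\rangle^5|\delta_wb(x')|^2|\partial u^w(x')|^2$. Hölder's inequality and (2.2) give
$$\|Z(x')\|_p\le Cp^4M_{2p}\,\varepsilon^3\rho(x'-y).$$
Apply Lemma 1 with the weight $\varpi(x')=(1+|x'-x|/L)^\beta e^{\beta\varepsilon|x'-x|}$. It yields
$$\sum_w|\delta_wF|^2\le C\|g\|_{\ell^2}^2\sup(Z/\varpi)^2.$$
Bound the supremum by the $\ell^p$ sum, apply (2.3), and estimate $\mathbb EF$ by (1.8). This gives

$$\|F\|_p\le C\big(\|g\|_{\ell^1}+p^5L^{3/p}\|g\|_{\ell^2}M_{2p}\big)\rho_*. \tag{2.8}$$

(b) *Local energy.* We have $Au=f$, where $f=zmu+U(1-K)\delta_y$. By (1.8), $\|f(x)\|_p\le C\varepsilon(1+M_p)\rho_*$.

Let $\tilde u=u-u_0$ with $u_0$ constant. For real, finitely supported $\vartheta$,
$$\langle\vartheta\tilde u,A\vartheta\tilde u\rangle=\mathrm{Re}\langle\vartheta^2\tilde u,f\rangle+\sum_{\text{bonds}}a_{vv'}(\vartheta_v-\vartheta_{v'})^2\,\mathrm{Re}(\tilde u_v^*\tilde u_{v'}).$$
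First take for $\vartheta$ a cutoff at scale $L$ around $x$. Then take the same cutoff times $\langle\cdot-x\rangle^{-\beta}$. In the second case, the term $C\beta^2\|\vartheta\tilde u/\langle\cdot-x\rangle\|^2$ is absorbed by Hardy's inequality, provided $\beta$ was fixed small enough. Hardy's inequality also controls the term with $f$ and the values of $\tilde u$ next to $x$. Writing $|\cdot|_L$ for the $\ell^2$ norm on the cube of side $L$ around $x$, we obtain

$$|\nabla u|_L+L^\beta|\nabla u(x)|\le CL^{-1}|u-u_0|_{2L}+CL|f|_{2L}. \tag{2.9}$$

(c) *Closing the estimate.* Split the cube of side $2L$ into $\nu^3$ subcubes $Q$, with means $u_Q$. Let $u_0$ be the mean over one subcube containing $x$. Poincaré's inequality gives
$$|u-u_0|_{2L}\le C\frac L\nu|\nabla u|_{2L}+CL^{3/2}\sum_Q|u_Q-u_0|.$$
Averaging over translates of a lattice path writes $u_Q-u_0$ as in step (a), with $\|g\|_{\ell^1}\le CL$ and $\|g\|_{\ell^2}\le C_\nu L^{-1/2}$.

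Insert this in (2.9), take $L^p$ norms, divide by $\rho_*$, and take the supremum over $x$. The larger cube is covered by boundedly many cubes of side $L$. So for a large fixed $\nu$ the term $C\nu^{-1}|\nabla u|_{2L}$ is absorbed on the left.

For the remaining component of $\partial u$, use $\varepsilon|u(x)|\le\varepsilon|u_0|+C\varepsilon L|\nabla u|_{2L}$. Apply (2.8) to $\varepsilon u_0$, for which $\|g\|_{\ell^1}\le C$ and $\|g\|_{\ell^2}\le CL^{-3/2}$. Since $\varepsilon L^{5/2}\le L^{-1/2}$, we arrive at

$$M_p\le CL^{3/2}+Cp^5L^{-\beta/2}M_{2p}. \tag{2.10}$$

Iterate (2.10) with $p_i=2^ip$ and $L_i\approx(C2^ip_i^5)^{2/\beta}$, so that the last coefficient is at most $2^{-i}$. This is allowed for $i<I\approx c\log(1/\varepsilon)$. Hence
$$M_p\le C\sum_{i<I}2^{-i(i-1)/2}L_i^{3/2}+C2^{-I(I-1)/2}\varepsilon^{-3/2}\le C_p,$$
which is (2.5).

(d) *Locality.* Apply (2.7) with $g$ supported in cell $x$. Multiply by $\langle w-x\rangle^\beta$, sum over $w$, and use Lemma 1 with $L=1$. This gives
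$$\mathbb E\sum_w\langle w-x\rangle^\beta|\delta_w\Psi(x,y)|^2\le C\,\mathbb E\sup_{x'}\langle x'-x\rangle^{-\beta}Z(x')^2\le C\varepsilon^6.$$
The last step bounds the supremum by a high $\ell^p$ sum. By the conditional Efron–Stein inequality, the left side of (2.6) with $p=2$ is at most $Cr^{-\beta/2}\varepsilon^3$. Interpolation with (2.5) finishes the proof. ∎

From now on the decay rate in $\rho$ may be reduced from line to line. The resolvent identity gives

$$\delta_xK(y,y')=-\sum_{x'}\Psi(x',y)\cdot\delta_xb(x')\,\Psi^x(x',y'). \tag{2.11}$$

Order $\mathbb Z^3$ lexicographically. Let $\mathcal F_x$ be generated by the $\omega_w$ with $w\le x$, and put $\Delta_xK=\mathbb E[\delta_xK\mid\mathcal F_x]$. Then $K-\bar K=\sum_x\Delta_xK$. By (2.2) and (2.5),

$$\|\delta_xK(y,y')\|_p+\|\Delta_xK(y,y')\|_p\le C\varepsilon^6\rho(y-x)\rho(y'-x). \tag{2.12}$$

Both kernels also have a **locality property**. They can be replaced by functions of $(\omega_w,\omega'_w)_{|w-x|\le r}$, with an $L^p$ error at most $r^{-\alpha}$ times the right side of (2.12). To see this, drop the terms with $|x'-x|>r/2$ in (2.11). Then approximate $\Psi$ by (2.6), and $b$ by (2.2) and the Efron–Stein inequality.

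## 3. The stiffness and the scattering amplitude in the long-wave limit

Define

$$k\cdot\bar ak=\inf_\varphi\ \mathbb E\sum_{\text{bonds of cell }0}a\,|\nabla(k\cdot x+\varphi)|^2,\qquad D=\bar a/\bar m. \tag{3.1}$$

The infimum is over bounded stationary $\varphi$. By (1.2), $\bar a$ is positive definite. Let $\nabla\psi_k$ be the minimizing field in the $L^2$ closure. It is linear in $k$, and $a\nabla\psi_k$ is orthogonal to stationary gradients. It describes the static twist of the spins under a uniform imposed gradient $k$.

Define the random number $\xi$ and the random matrix $\Xi$ by

$$\xi=\mathbb E\Big[\sum_v\delta_0m_v\,\Big|\,\mathcal F_0\Big],\qquad k'\cdot\Xi k=\mathbb E\Big[\sum_{\text{bonds}}\nabla\psi_{k'}\,\delta_0a\,\nabla\psi^0_k\,\Big|\,\mathcal F_0\Big]. \tag{3.2}$$

They measure the change of the total moment and of the total twist energy caused by one $\omega_x$. Increments like $\Xi$ are known to govern the fluctuations of the effective conductance of random networks [14].

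Put
$$P(k)=k\cdot\bar ak-\zeta\bar m+\kappa\chi(k)^2,\qquad \tau=\sqrt\kappa\,\chi/P.$$
We take $\zeta_*>2\|D\|$. For $\theta$ small and $\kappa$ large we have $\mathrm{Re}\,P\ge c$ everywhere, and $\chi\ge1/2$ where $k\cdot Dk\le2\zeta_*$.

**Lemma 4.** *As $\varepsilon\to0$, $\bar K(k)\to K_0(k)=\kappa\chi^2/P$, locally uniformly in $(k,\zeta)$ and with all derivatives. The function*
$$Q_\varepsilon(k,k')=\mathbb E\big[\langle e_k,\Delta_0Ke_{k'}\rangle\langle e_{k'},\delta_0Ke_k\rangle\big]$$
*is uniformly Lipschitz, is bounded by $C\chi_\varepsilon(k')$, and converges to*

$$Q_0(k,k')=\tau(k)^2\tau(k')^2\,\mathbb E(k'\cdot\Xi k-\zeta\xi)^2. \tag{3.3}$$

*Here $k,k',\zeta$ may vary along convergent sequences.*

*Proof.* We use the classical corrector argument [15]. Let $u=B^{-1}Ue_k$ and $u_0=\varepsilon^{-1}\tau e_k(1+i\varepsilon\varphi)$. Choose $\varphi$ so that $\nabla(k\cdot x+\varphi)$ is within $\delta$ of $\nabla\psi_k$ in $L^2$.

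By (1.6), $\partial(u-u_0)$ is bounded in the per-cell norm. Write $\varepsilon(u-u_0)=e_kg$, with $g$ stationary. Then $\nabla g=O(\varepsilon)$, so by ergodicity $g$ tends weakly, along a subsequence, to a constant $t$. The field $\nabla(u-u_0)$ tends weakly to $it\nabla(k\cdot x)$ plus a limit of stationary gradients. Therefore
$$c\|\partial(u-u_0)\|^2\le|(u-u_0,Ue_k-Bu_0)|\to|t|\,|\sqrt\kappa\chi-\tau P|+O(\delta)=O(\delta).$$
Letting $\delta\to0$ gives $\bar K(k)\to\sqrt\kappa\chi\tau=K_0$ and

$$(\Psi e_k)(x)\to\tau(k)\,(i\nabla\psi_k(x),1)\quad\text{in }L^2. \tag{3.4}$$

By (1.8), $\bar K$ is bounded and analytic for $|\zeta|<\zeta_*$ and $k$ in a fixed complex strip. Vitali's theorem gives convergence of the derivatives.

By (2.5), the convergence (3.4) holds in every $L^p$. In particular, the sums in (3.2) converge. Equation (2.11) now gives
$$\langle e_{k'},\delta_0Ke_k\rangle\to-\tau(k)\tau(k')\Big(\sum\nabla\psi_{k'}\,\delta_0a\,\nabla\psi_k^0-\zeta\sum\delta_0m\Big).$$
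The limit is symmetric in $k,k'$ because $K$ is symmetric. Conditioning on $\mathcal F_0$ gives (3.3).

The Lipschitz bound follows from (2.12). Finally, $\|(\Psi e_{k'})(x)\|_2\le C\chi_\varepsilon(k')$ because $N$ is bounded. Interpolation with $L^6$ gives $\|(\Psi e_{k'})(x)\|_3\le C\chi_\varepsilon(k')^{1/2}$. Two such factors enter $Q_\varepsilon$, and Hölder's inequality gives the stated bound. ∎

For real $\zeta>0$,
$$1-K_0=\bar m\,(k\cdot Dk-\zeta)/P$$
vanishes on the ellipsoid $k\cdot Dk=\zeta$, which we call the *shell*. On the shell,

$$P=\kappa\chi^2,\qquad\tau^2=1/P,\qquad\partial_\zeta K_0=\bar m/P>0. \tag{3.5}$$

Hence there is a real $\zeta_\varepsilon=\hat q\cdot D\hat q+o(1)$ at which $\bar K(\hat q)=1$. For $\zeta$ near $\zeta_\varepsilon$, $|1-\bar K(k)|\ge c$ away from a small neighbourhood of the shell. At large $k$ this follows from $|\bar K|\le C\chi_\varepsilon^2$.

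## 4. The Dyson equation for the averaged Green function

Take $\zeta=\zeta_\varepsilon+\varepsilon^3\lambda$, with $\lambda$ in a compact subset of the upper half-plane. Then $\|G\|\le C\varepsilon^{-3}$.

Write $X\prec Y$ if $\|X\|_p\le C_{p,\delta}\,\varepsilon^{-\delta}Y$ for all $p<\infty$ and $\delta>0$. This relation survives a maximum over polynomially many variables. Call a quantity *negligible* if it is smaller than every power of $\varepsilon$. By (1.9), $G(y,y')$ is negligible, also after summation, for $|y-y'|>\varepsilon^{-5}$.

**Lemma 5.** *We have*

$$(G-1)(y,y')\prec\varepsilon^3,\qquad\sum_{y'}|(G-1)(y,y')|^4\prec\varepsilon^{15/2}. \tag{4.1}$$

*Proof.* Fix a small $\delta>0$. Put $\eta=\varepsilon^{3-\delta}$ and $\zeta'=\mathrm{Re}\,\zeta+i\eta$. In this proof a prime on $K$, $G$, $\mathcal R$ or $z$ means evaluation at $\zeta'$.

(a) *The averaged operator.* Let $d(k)$ be the real function $1-\bar K(k)$ evaluated at $\mathrm{Re}\,\zeta$. Define a multiplier $\Pi\ge1$ by
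$$\Pi(k)^2=1+\vartheta(k)\,(d(k)^2+\eta^2)^{-1/2},$$
where $\vartheta$ is a smooth cutoff equal to $1$ near the shell. By (3.5), $G_0=(1-\bar K')^{-1}=\Pi Y\Pi$ with $\|Y\|\le C$. The symbol of $G_0$ is analytic for $|\mathrm{Im}\,k|<c\eta$, so its kernel is negligible beyond distance $\varepsilon^{-5}$.

By Lemma 4, the level sets of $d$ near the shell are smooth and uniformly convex. By stationary phase, the Fourier transforms of smooth measures on them decay as the inverse distance. Integrating over the level sets, the kernel $s$ of $\Pi^2-1$ satisfies
$$|s(x)|\le C\varepsilon^3\log(1/\varepsilon)\,(1+\varepsilon|x|)^{-1}.$$
Integration by parts shows that it is negligible for $|x|>\varepsilon^{-5}$. Hence

$$\|s\|_{\ell^\infty}\prec\varepsilon^3,\qquad\|s\|_{\ell^3}\prec\varepsilon^2,\qquad\|\Pi\|^2\le C/\eta. \tag{4.2}$$

(b) *The fluctuating part.* Let $V=K'-\bar K'$. Let $V_\Lambda$ be its restriction to the ball $\Lambda$ of radius $\varepsilon^{-7}$ around $y$, and put $X=\Pi V_\Lambda\Pi$.

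Let $H_x$ be the Hermitian real or imaginary part of $\delta_xV_\Lambda$. By (2.12) and (4.2), the kernel of $\sum_xH_x\Pi^2H_x$ is $\prec\varepsilon^6\rho$. By the Schur test its norm is $\prec\varepsilon^3$. Thus
$$\Big\|\sum_x(\Pi H_x\Pi)^2\Big\|\prec\varepsilon^3/\eta=\varepsilon^\delta.$$
The operator $X$ acts in a fixed space of dimension $|\Lambda|$, so (2.4) gives $\|X\|\prec\varepsilon^{\delta/2}$. Outside an event of negligible probability, $\|X\|\le\varepsilon^{\delta/4}$.

Now expand
$$G'=\sum_{i<I}G_0(VG_0)^i+G'(VG_0)^I,\qquad I=\lceil20/\delta\rceil.$$
Let $f,g$ be supported within distance $\varepsilon^{-6}$ of $y$. In $\langle f,G'g\rangle$ we may replace $V$ by $V_\Lambda$ with negligible error, by the decay of the kernels. We have $\Pi(V_\Lambda G_0)^i=(XY)^i\Pi$ and $\|G'\|\le C\varepsilon^{-3}$. Therefore

$$|\langle f,G'g\rangle|\le C\|\Pi f\|\,\|\Pi g\|. \tag{4.3}$$

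(c) *Lowering the imaginary part.* We use
$$\mathcal R-\mathcal R'=(z-z')\mathcal R'm\mathcal R'+(z-z')^2\mathcal R'm\mathcal Rm\mathcal R',$$
together with $\|m^{1/2}\mathcal Rm^{1/2}\|\le1/\mathrm{Im}\,z$ and the identity
$$\|m^{1/2}\mathcal R'Ug\|^2=\mathrm{Im}\langle g,G'g\rangle/\mathrm{Im}\,z'.$$
The same identity holds with $\mathcal R'^*$ in place of $\mathcal R'$. It follows that (4.3) holds for $G$, with constant $C\varepsilon^{-\delta}$.

(d) *Conclusion.* Write $G-1=K+KGK$. From (1.8), (4.2) and Young's inequality,
$$\|\Pi K\delta_y\|\prec\varepsilon^{3/2},\qquad\|\Pi K^*f\|\prec\min\big(\varepsilon^{3/2}\|f\|_{\ell^1},\ \varepsilon\|f\|_{\ell^{6/5}},\ \eta^{-1/2}\|f\|_{\ell^2}\big).$$
Test the column $(G-1)\delta_y$ against $f$ supported within distance $\varepsilon^{-5}$ of $y$. Since $\delta$ is arbitrary, its $\ell^\infty$, $\ell^6$ and $\ell^2$ norms are $\prec\varepsilon^3$, $\prec\varepsilon^{5/2}$ and $\prec1$ respectively. On the exceptional event we use (1.9). The inequality $\|\cdot\|_{\ell^4}^4\le\|\cdot\|_{\ell^2}\|\cdot\|_{\ell^6}^3$ completes the proof. ∎

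**Lemma 6.** *There is $\alpha>0$ such that, uniformly in $k$,*

$$\bar G(k)\,[1-\bar K(k)-\Sigma(k)]=1+O(\varepsilon^\alpha), \tag{4.4}$$

$$\Sigma(k)=\varepsilon^3\int_{[-\pi/\varepsilon,\pi/\varepsilon]^3}\frac{dk'}{(2\pi)^3}\,Q_\varepsilon(k,k')\,\bar G(k'). \tag{4.5}$$

*Moreover, $\Sigma(k)$ and each of its $k$-derivatives are $\prec\varepsilon^3$.*

*Proof.* (a) *Concentration of $G$.* We have $\delta_xG=G^x\,\delta_xK\,G$. Put $g_y(x)=\sum_w|G(y,w)|\rho(w-x)$. By (4.1) and Young's inequality, $\sum_xg_y(x)^4\prec\varepsilon^{-9/2}$.

By (2.12), $|\delta_xG(y,y')|$ is at most $\varepsilon^6g^x_y(x)g_{y'}(x)$ times a factor $\prec1$. Apply (2.3) with $p=2$ and the Cauchy–Schwarz inequality, and use that $G^x$ has the same law as $G$. This gives

$$\|(G-\bar G)(y,y')\|_2\prec(\varepsilon^{12}\varepsilon^{-9/2})^{1/2}=\varepsilon^{15/4}. \tag{4.6}$$

Here and below we use that multiplying a polynomially bounded variable by a factor $\prec1$ changes its $L^2$ norm by at most a factor $\varepsilon^{-\delta}$, up to a negligible term.

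(b) *An exact identity.* The increment $\Delta_xK$ has zero mean in $\omega_x$, and $G^x$ does not depend on $\omega_x$. Hence
$$\mathbb E[(K-\bar K)G]=\sum_x\mathbb E[\Delta_xK\,(G-G^x)]=\sum_x\mathbb E[\Delta_xK\,G^x\,\delta_xK\,G].$$
Put $Y_x=\Delta_xK\,\bar G\,\delta_xK$ and $\Sigma=\sum_x\mathbb EY_x$. The symbol of $\Sigma$ is (4.5). Averaging $(1-K)G=1$ gives

$$(1-\bar K-\Sigma)\bar G=1+\mathbb E[(\mathcal E_1+\mathcal E_2)G], \tag{4.7}$$

where
$$\mathcal E_1=\sum_x\Delta_xK\,(G^x-\bar G)\,\delta_xK,\qquad\mathcal E_2=\sum_x(Y_x-\mathbb EY_x).$$

(c) *The errors.* By (2.12) and (4.1), $Y_x(y,y')\prec\varepsilon^9\rho(y-x)\rho(y'-x)$. So $\Sigma(y,y')\prec\varepsilon^6\rho(y-y')$, which proves the last assertion of the lemma. In the same way, (4.6) gives
$$\|\mathcal E_1(y,y')\|_2\prec\varepsilon^{6+3/4}\rho(y-y').$$

In $\mathcal E_2$, use the locality property of Section 2 to replace each $Y_x$ by a function of the variables within distance $r$ of $x$. The new terms are independent at distances greater than $2r$. Adding their variances gives
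$$\|\mathcal E_2(y,y')\|_2\prec\varepsilon^6\big(r^{-\alpha}+(\varepsilon r)^{3/2}\big)\rho(y-y').$$
Choose $r=\varepsilon^{-1/2}$. After decreasing $\alpha$, we have $\sum_y\|\mathcal E_i(0,y)\|_2\le C\varepsilon^{3+\alpha}$ for $i=1,2$.

Finally, the operator bound on $G$ gives $\|(Ge_k)(y)\|_2\le C\varepsilon^{-3}$. Applying (4.7) to $e_k$ and evaluating at $0$ proves (4.4). ∎

## 5. Energy spectrum and damping of spin waves

**Theorem.** *Assume (A1)–(A3). Let $T=0$, $h\ge0$, or $T>0$, $h>0$. With $D$, $\xi$, $\Xi$ given by (3.1) and (3.2), put $E_0(q)=q\cdot Dq$ and*

$$\Gamma(q)=\frac{E_0(q)^{5/2}\,\mathbb E\xi^2+\frac13E_0(q)^{3/2}\,\mathbb E|D^{-1/2}\Xi q|^2}{4\pi\,\bar m^2\sqrt{\det D}}. \tag{5.1}$$

*There is a real function $E(q)=h+E_0(q)+o(|q|^2)$ such that, for every $\lambda$ with $\mathrm{Im}\,\lambda>0$,*

$$|q|^5\,\mathcal G\big(q,E(q)+|q|^5\lambda\big)-\frac1{\lambda+i|q|^{-5}\Gamma(q)}\to0\qquad(q\to0). \tag{5.2}$$

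*For every fixed $t_0$, uniformly in $|t|\le t_0|q|^{-5}$,*

$$\int e^{-iEt}\mu_q(dE)=e^{-iE(q)t-\Gamma(q)|t|}+o(1). \tag{5.3}$$

*Proof.* It suffices to consider sequences $q\to0$ along which $\hat q$ converges. Let $\zeta_0=\hat q\cdot D\hat q$ in the limit, and take $\zeta=\zeta_\varepsilon+\varepsilon^3\lambda$ as in Section 4.

(a) *The self-energy.* Write $1-\bar K-\Sigma=F_1-iF_2$, with $F_1,F_2$ real. By Lemmas 4 and 6, $F_1\to1-K_0$ locally in $C^2$, while $F_2$ and its gradient are $\prec\varepsilon^3$.

On the surface $F_1=0$, equation (4.4) and $|\bar G|\le C\varepsilon^{-3}$ give $|F_2|\ge c\varepsilon^3$. The inequality $\mathrm{Im}\,\bar G\ge0$ then gives $F_2>0$ there. Near the shell, use coordinates $(F_1,\phi)$, with $\phi$ running over this surface. Then
$$\bar G=\frac{1+O(\varepsilon^\alpha)}{F_1-iF_2(0,\phi)},\qquad c\varepsilon^3\le F_2(0,\phi)\prec\varepsilon^3.$$
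The integral of $|\bar G|$ over this neighbourhood is $O(\log(1/\varepsilon))$. So the error term contributes $o(1)$ to $\varepsilon^{-3}\Sigma$.

Near the shell we apply the Sokhotski formula, which is justified because $Q_\varepsilon$ is uniformly Lipschitz. Elsewhere we use dominated convergence, with $|Q_\varepsilon|\le C\chi_\varepsilon$. The result is

$$\varepsilon^{-3}\Sigma(\hat q)\to\Sigma_0(\hat q)=\int\frac{dk'}{(2\pi)^3}\,\frac{Q_0(\hat q,k')}{1-K_0(k')-i0}. \tag{5.4}$$

This limit is independent of $\lambda$ and continuous in $\hat q$. Put $\Omega(\hat q)=P(\hat q)\Sigma_0(\hat q)/\bar m$. By (3.5), $\varepsilon^{-3}(1-\bar K(\hat q))\to-\lambda\bar m/P(\hat q)$. So (4.4) gives

$$-\frac{\bar m}{P(\hat q)}\,\varepsilon^3\bar G(\hat q)\to\frac1{\lambda+\Omega(\hat q)}. \tag{5.5}$$

(b) *Return to the physical Green function.* The stationary function $m-\bar m/n_0$ is orthogonal to constants. By ergodicity it is an $L^2$ limit of functions $\nabla^*g$ with $g$ bounded and stationary. Also $e^{iq\cdot R_v}=e_{\hat q}+O(\varepsilon)$. Consequently
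$$f_q-\bar m\,e_{\hat q}/n_0=\partial^*g_\varepsilon,\qquad\|g_\varepsilon\|=o(\varepsilon^{-1}),$$
in the per-cell norm. Each of $f_q$ and $e_{\hat q}$ is $\partial^*$ of a field of norm $O(\varepsilon^{-1})$.

By (1.4), replacing $f_q$ by $\bar me_{\hat q}/n_0$ in (1.3) costs $o(\varepsilon^{-5})$. Now (1.7) gives
$$\varepsilon^5\mathcal G=-\frac{\bar m}{\kappa\chi(\hat q)^2}\,\varepsilon^3\bar G(\hat q)+o(1).$$
Since $P=\kappa\chi^2$ on the shell, the limit of $\varepsilon^5\mathcal G$ is (5.5). Define

$$E(q)=h+\varepsilon^2\zeta_\varepsilon-\varepsilon^5\,\mathrm{Re}\,\Omega(\hat q). \tag{5.6}$$

(c) *The width.* From (3.3), (3.5) and (5.4),
$$\mathrm{Im}\,\Omega=\frac\pi{\bar m^2}\int\frac{dk'}{(2\pi)^3}\,\delta(k'\cdot Dk'-\zeta_0)\ \mathbb E(k'\cdot\Xi\hat q-\zeta_0\xi)^2.$$
The auxiliary parameters $\theta$ and $\kappa$ have cancelled. The cross term is odd in $k'$ and vanishes. The substitution $k'=D^{-1/2}k''$ gives $\varepsilon^5\,\mathrm{Im}\,\Omega=\Gamma(q)$, which proves (5.2).

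The two terms in (5.2) are Stieltjes transforms of probability measures. The rescaled measure $\mu_q$ therefore converges weakly to the Cauchy law, or to a point mass if $\Gamma=0$. Its characteristic function converges locally uniformly, which is (5.3). ∎

**Comparison with (0.1).** When $D$ is a scalar, (5.1) becomes

$$\Gamma=\frac{Dq^5}{4\pi}\left[\frac{\mathbb E\xi^2}{\bar m^2}+\frac{\mathbb E|\Xi\hat q|^2}{3\bar a^2}\right]. \tag{5.7}$$

Let $\mathcal M_x$ be the total moment of cell $x$. The martingale decomposition gives $\mathbb E\xi^2=\sum_x\mathrm{Cov}(\mathcal M_0,\mathcal M_x)$. So the first term is the exact counterpart of $\tilde S(0)/n$, and at $T=0$ it equals $S(0)/n$.

Formula (0.1) results if the local stiffness is assumed to follow the square of the local magnetization, that is, if $\Xi$ is $2\bar a\xi/\bar m$ times the unit matrix. The bracket is then $(1+\frac43)\tilde S(0)/n$. In general the second term is a separate quantity, and (5.7) gives the lower bound $\Gamma\ge Dq^5\,\mathbb E\xi^2/(4\pi\bar m^2)$.

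**Positivity of the damping.** For the saturated random packing, $S(0)>0$ by [11], so $\Gamma>0$ at $T=0$.

For an example at every temperature, let each cell hold one fixed atom and, independently with probability $1/2$, a second one. Adding an atom raises all moments, because (2.1) is monotone. Hence $\mathbb E\xi^2>0$.

The damping can also be positive when (0.1) vanishes. Take $T=0$, and let $\mathbf i$ be the first unit vector. Place atoms at $x$ and $x+\omega_x\mathbf i$, where $\omega_x$ is $0.30$ or $0.31$ with equal probability. Let $J=2$ for $R<0.305$, $J=1$ for $0.305\le R\le1.02$, and $J=0$ beyond. Then $S(0)=0$, and only the bond inside each cell is random.

The rank-one resolvent formula at $\zeta=0$ and (3.4) show that changing this bond multiplies $\nabla\psi_{\mathbf i}$ on it by a factor between $1/2$ and $2$. So $\mathbb E[\Xi_{11}\mid\omega_0=0.30]>0$, unless that gradient vanishes almost surely.

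Suppose it does vanish, and average the equation $\nabla^*a\nabla\psi_{\mathbf i}=0$ at the atom at $0$. The contributions of the six lattice neighbours cancel. The atom at $-\mathbf i+\omega_{-\mathbf i}\mathbf i$ contributes a mean difference $-1$, which is a contradiction. Thus $\Gamma>0$ for $q\parallel\mathbf i$.

**Range of validity.** For $T>0$ the theorem concerns equations (1.1) and (2.1), which omit magnon–magnon collisions. At $T=0$ there is no approximation. Assumption (A1) excludes arbitrarily large voids, and no rate of convergence in (5.2) is claimed. The proof uses only (1.2), (2.2) and the bounds on $a$ and $m$. It therefore applies also to scalar vibrations of a network with springs $a$ and masses $m$. There $z$ is the squared frequency, and (5.1) gives the Rayleigh $q^4$ law for sound with its exact coefficient.
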